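# Model specification tests for regressions with more parameters than observations: detection boundaries without sparsity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the link function of a regression can be checked if the number $p$ of coefficients is arbitrary and no sparsity is assumed. For Gaussian predictors, the dimension acts as a measurement error on the regression index, with reliability $n/(n+p)$. This gives the detection boundary for an arbitrary null class of links when $n^{1+\eta}\le p\le n^2$, and for generalized linear models in every dimension. Against a departure of Hermite rank $k$ from linearity, the boundary is $n^{-1/2}(1+p/n)^{\nu/2}$. Here $\nu=1$ if the errors are independent of the predictors, $\nu=k$ if only their conditional mean is restricted, and $\nu=k+1$ if the test must also be valid for all standardized non-Gaussian designs with bounded moments. The parametric rate is therefore attainable exactly when $p=O(n)$, and local departures remain detectable as long as $p=o(n^{1+1/\nu})$. For $p\gg n$, the first boundary is attained by a weighted residual empirical process with distribution-free critical values that are valid in finite samples. The lower bounds hold for all tests. They rest on a leave-one-out inequality for the Fisher information of a mixture.

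**Key words:** Detection boundary, distribution-free test, Fisher information, non-sparse regression, weighted residual empirical process.

## 1 Introduction

We ask whether the form of a regression function can be checked when its coefficients are too numerous to be estimated. We observe $n$ independent copies of $(X,Y)\in\mathbb R^p\times\mathbb R$ from the model
$$
Y=m(T)+\varepsilon,\qquad T=\beta^\top(X-EX),\qquad \operatorname{var}(T)=1,\qquad E(\varepsilon\mid X)=0. \tag{1.1}
$$
The vector $\beta$ is unknown and may be dense, and $p=p_n$ is unrestricted. The null hypothesis is that the link $m$ belongs to a given class $\mathcal M$. The classes $\{t\mapsto\Lambda(\vartheta_1+\vartheta_2t)\}$ give the linear, logistic, probit and log-linear models.

In fixed dimension, tests based on residual processes detect alternatives at distance $n^{-1/2}$ (Stute, 1997; Stute and Zhu, 2002; Stute, Xu and Zhu, 2008). Tan and Zhu (2019) let the dimension diverge in single-index models. Tan, Guo and Zhu (2022) treated general parametric models by weighted residual empirical processes, under $p^3\log^6n=o(n)$. They obtained the rate $n^{-1/2}$ with a bootstrap, and $n^{-1/4}$ after a martingale transformation. Hu, Li and Xia (2026) require $p^3\log n=o(n)$ for a related statistic. Tan, Guo and Zhu close by asking for tests that assume only $E(\varepsilon\mid X)=0$ and allow $p>n$.

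The available tests for $p>n$ concern sparse models (Shah and Bühlmann, 2018; Janková et al., 2020; Tan, Tang and Zhu, 2026). The usual argument for this restriction is that a design matrix of rank $n$ can fit every vector of means. That argument concerns inference conditional on the design. It leaves open what can be done with random predictors.

We answer this question for departures in the link. Consider the alternatives
$$
H_{1n}:\quad m=m_0+r_nS,\qquad m_0\in\mathcal M,\quad 0<r_n\to0, \tag{1.2}
$$
where the first nonzero Hermite coefficient of $S$ has order $k\ge2$. For the linear null model, we prove that the smallest detectable order of $r_n$ is as follows.

| Null laws under which the level must hold | Detection boundary | Tends to zero when |
|---|---|---|
| Gaussian $X$, errors independent of $X$ | $n^{-1/2}(1+p/n)^{1/2}$ | $p=o(n^2)$ |
| Gaussian $X$, $E(\varepsilon\mid X)=0$ | $n^{-1/2}(1+p/n)^{k/2}$ | $p=o(n^{1+1/k})$ |
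| Any standardized $X$ with bounded moments, $E(\varepsilon\mid X)=0$ | $n^{-1/2}(1+p/n)^{(k+1)/2}$ | $p=o(n^{1+1/(k+1)})$ |

For a quadratic departure, the three critical dimensions are $n^2$, $n^{3/2}$ and $n^{4/3}$. The tests for the first two rows need no knowledge of the covariance of $X$.

For standard Gaussian predictors, the second row holds for all generalized linear models. It is an instance of a formula that covers every null class of links (Theorem 5.1). We also construct a test of linearity that is valid under moment bounds and a bound on the norm of the coefficients alone, and that has power for $p=o(n^{1+1/(2k+1)})$.

The table shows that independence of the errors, which Tan, Guo and Zhu regard as a limitation of their method, has real statistical value. Dropping it costs nothing in rate when $p=O(n)$, and costs a power of $p/n$ afterwards.

Several ingredients are known. Proportionality of $\operatorname{cov}(X,Y)$ and $\operatorname{cov}(X)\beta$ for Gaussian predictors is due to Brillinger (1982). The strength of a dense linear signal can be tested and estimated when $p=o(n^2)$ and the covariance is known (Ingster, Tsybakov and Verzelen, 2010; Dicker, 2014; Kong and Valiant, 2018). For $p\asymp n$, Chen, Liu and Mukherjee (2024) use moment identities for inference in generalized linear models, and Sawaya, Uematsu and Imaizumi (2024) estimate the link by treating the fitted index as a noisy covariate.

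The main difficulty here is the lower bound. Both hypotheses contain a strong signal in an unknown direction, so the usual second-moment comparison with pure noise fails. We replace it by Proposition 2.

Sections 2 and 3 construct the tests and give their null behaviour. Section 4 studies their power, Section 5 establishes the detection boundaries, and Section 6 discusses limitations. All proofs are in the Supplementary Material at the end of the paper.

## 2 Weighted residual processes along an estimated index

Let $G\sim N(0,1)$, and let $h_0,h_1,\dots$ be the orthonormal Hermite polynomials. Write
$$
c_j(m)=E\{m(G)h_j(G)\},\qquad q=\frac n{n+p}.
$$
The Hermite rank of $S$ is the least $j$ with $c_j(S)\ne0$. We write $\varepsilon=Y-E(Y\mid X)$, and $|\cdot|$ is the Euclidean norm.

The level $\zeta\in(0,1)$, the integers $L\ge k\ge2$ and the constants $A,B\ge1$ are fixed. Generic constants $C$ do not depend on $n$ or $p$. Limits are taken along arbitrary sequences of laws satisfying the stated conditions, so the conclusions are uniform over those laws. Define the class of links
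$$
\mathcal L=\{m:\ |m(t)|\le Ae^{A|t|}\text{ for all }t,\ \ c_1(m)\ge1/A\}.
$$

(A1) $X$ is Gaussian with a nonsingular covariance matrix $\Sigma$.

(A2) $EY^8\le B$ and $E\varepsilon^2\ge1/B$.

(A3) Model (1.1) holds with $m\in\mathcal L$, and the eigenvalues of $\Sigma$ lie in $[1/B,B]$.

Condition (A2) allows discrete responses and arbitrary heteroscedasticity. The bound on $c_1(m)$ fixes the sign of $\beta$ and says that $Y$ is correlated with the index, as it is for a strictly increasing link. Condition (A3) is used only for power.

Split the sample into parts of sizes $n_1=\lfloor n/2\rfloor$ and $n_2=n-n_1$. From the first part compute
$$
\hat b=n_1^{-1}\sum_{i\le n_1}(Y_i-\bar Y)X_i,
$$
replacing $\hat b$ by a fixed unit vector if it vanishes. Let $Z$ be $\hat b^\top X$, standardized conditionally on $\hat b$. Let $\varrho$ be its conditional correlation with $T$.

**Proposition 1.** *Under (1.1), (A1) and (A2), $E\{Yh_j(Z)\mid\hat b\}=c_j(m)\varrho^j$ for every $j$. If (A3) also holds, then $P(\varrho>0)\to1$ and $\sqrt q/\varrho=O_p(1)$.*

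When $p\gg n$, the estimated index is almost uncorrelated with the true one. The remaining correlation is nevertheless enough for testing.

### 2.1 The test statistics

All three statistics are computed on the second part of the sample. The first two test linearity. They are invariant under affine transformations of $Z$, so they can be computed directly from $\hat b^\top X_i$.

The first uses the weighted residual empirical process
$$
\hat U_n(t,\alpha)=\frac{\sum_i(Z_i-\bar Z)\,I(Y_i-\alpha Z_i\le t)}{\{\sum_i(Z_i-\bar Z)^2\}^{1/2}},\qquad KS_n=\inf_{\alpha\in\mathbb R}\sup_{t\in\mathbb R}|\hat U_n(t,\alpha)|.
$$
This is a minimum distance statistic of the type studied by Koul (2002). We compare it with the upper $\zeta$-quantile of
$$
K^*=\max_{l\le n_2}\Big|\sum_{i\le l}(G_i-\bar G)\Big|\Big/\Big\{\sum_{i\le n_2}(G_i-\bar G)^2\Big\}^{1/2},
$$
where the $G_i$ are independent standard normal variables. By Donsker's theorem, $K^*$ converges to the Kolmogorov distribution.

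For the second statistic, regress $Y$ on $1,Z,\dots,Z^L$. Let $W_n$ be the Wald statistic for the last $L-1$ coefficients, with the covariance estimator of White (1980). This is a split-sample form of the test of Ramsey (1969). Its critical value is the upper $\zeta$-quantile of $\chi^2_{L-1}$.

The third statistic tests an arbitrary class $\mathcal M\subset\mathcal L$ when $X\sim N(0,I_p)$, so that $Z=\hat b^\top X/|\hat b|$. Let $\hat\mu$ and $\hat\Omega$ be the sample mean and covariance of $(Yh_j(Z))_{0\le j\le L}$. Let $\hat\kappa$ be the fourth central sample moment of $Y$, and put $\epsilon_n^2=4\hat\kappa^{1/2}/(\zeta n_1)$. With $\mu(m_0,\rho)=(c_j(m_0)\rho^j)_{0\le j\le L}$, define
$$
MD_n=\inf\ n_2\{\hat\mu-\mu(m_0,\rho)\}^\top\hat\Omega^{-1}\{\hat\mu-\mu(m_0,\rho)\}.
$$
The infimum is over $m_0\in\mathcal M$ and $|\rho|\le1$ such that $\big||\hat b|\rho-c_1(m_0)\big|\le\epsilon_n$. An empty infimum is $\infty$. We reject when $MD_n$ exceeds the upper $\zeta/2$-quantile of $\chi^2_{L+1}$.

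### 2.2 Null distributions

**Theorem 2.1.** *Assume (A1), and let $p$ be arbitrary.*

*(i) If $E(Y\mid X)$ is affine and $\varepsilon$ is independent of $X$, then $P(KS_n>x)\le P(K^*>x)$ for every $x$ and every $n\ge4$.*

*(ii) If $E(Y\mid X)$ is affine and (A2) holds, then $W_n\to\chi^2_{L-1}$ in distribution.*

*(iii) If $X\sim N(0,I_p)$, (A2) holds, and (1.1) holds with $m\in\mathcal M$, then $MD_n$ rejects with probability at most $\zeta+o(1)$.*

## 3 Tests for non-Gaussian predictors

For non-Gaussian predictors, $E(Y\mid Z)$ can be nonlinear even if $E(Y\mid X)$ is affine. We therefore use moment identities that do not depend on the shape of the design, under the following condition.

(A4) $E|v^\top X|^{4k}\le B$ for every unit vector $v$.

Form $2k+2$ disjoint blocks of size $\lfloor n/(2k+2)\rfloor$. Let $\mathbb E_l$ denote the average over block $l$. Put $\hat a_l=\mathbb E_lY$, $\hat b_l=\mathbb E_l(YX)$ and $b=E(YX)$. Define
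$$
\hat\tau=\mathbb E_{k+2}\Big\{(Y-\hat a_{k+1}-\hat b_{k+1}^\top X)\prod_{l\le k}\hat b_l^\top X\Big\},\qquad R_n=nq^{k+1}\hat\tau^2.
$$
The mean of $\hat\tau$ is $\tau=E\{(Y-EY-b^\top X)(b^\top X)^k\}$. It vanishes for a linear model with standardized predictors.

Standardization can be replaced by a bound on the coefficients. With $\xi\sim N(0,I_p)$ and $\mathrm i^2=-1$, define the real polynomial
$$
g(x;b_1,\dots,b_k)=E\prod_{l\le k}b_l^\top(x+\mathrm i\xi).
$$
It satisfies $g(x;b,\dots,b)=\sqrt{k!}\,|b|^kh_k(b^\top x/|b|)$. Let $\tilde X=(1,X^\top)^\top$ and
$$
(\hat\tau_0,\hat\gamma)=\mathbb E_{k+1}\{(Y,\tilde X)\,g(X;\hat b_1,\dots,\hat b_k)\}.
$$
Let $\hat\gamma'$ be the copy of $\hat\gamma$ computed from the other $k+1$ blocks, and set
$$
R_n'=nq^kp^{-1/2}\big(\hat\tau_0^2-4B^2\hat\gamma^\top\hat\gamma'\big).
$$

**Theorem 3.1.** *Assume (A2), (A4), $n\ge2k+2$ and $E(Y\mid X)=\theta^\top\tilde X$. There is a constant $C_*=C_*(B,k,\zeta)$ such that, for every $p$:*

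*(i) if $EX=0$ and $\operatorname{cov}(X)=I_p$, then $P(R_n>C_*)\le\zeta$;*

*(ii) if $|\theta|\le B$, then $P(R_n'>C_*)\le\zeta$.*

We use $C_*$ as the critical value of both tests.

## 4 Power analysis

The relevant distance between a link and the null class is
$$
D_{n,L}^2(m,\mathcal M)=n\inf_{m_0\in\mathcal M}\sum_{j=0}^Lq^j\{c_j(m)-c_j(m_0)\}^2. \tag{4.1}
$$
For the local alternatives (1.2) we impose one more condition.

(A5) The null class is $\mathcal M_\Lambda=\{\Lambda(\vartheta_1+\vartheta_2t):\vartheta\in\Theta\}$, where $\Theta\subset\mathbb R\times(0,\infty)$ is compact and convex. The functions $\Lambda$, $m_0\in\mathcal M_\Lambda$ and $S$ are fixed and continuously differentiable. They satisfy $\Lambda'>0$ and $\Lambda'(t)+|S'(t)|\le Ce^{C|t|}$. The Hermite rank of $S$ is $k\ge2$.

We take $A$ so large that $\mathcal L$ contains all these null links, and the alternative links with $r_n\le1$. The requirement $k\ge2$ is a normalization: locally, the two parameters $\vartheta$ absorb the coefficients $c_0$ and $c_1$. The *linear case* is $\Lambda(t)=t$. After centering, both departures in the first simulation study of Tan, Guo and Zhu (2022) are of this form with $k=2$.

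**Theorem 4.1.** *Assume (A2).*

*(i) Under (A1) and (A3), the power of $W_n$ tends to one if $n\sum_{j=2}^Lq^jc_j(m)^2\to\infty$. Its lower limit exceeds $\zeta$ if this quantity is bounded away from zero.*

*(ii) Assume (A1), (A3), and (1.2) in the linear case of (A5), with $\varepsilon$ independent of $X$. If $p/n\to\infty$ and $nqr_n^2\to\infty$, the power of $KS_n$ tends to one.*

*(iii) If $X\sim N(0,I_p)$, (A3) holds and $D_{n,L}(m,\mathcal M)\to\infty$, the power of $MD_n$ tends to one. Under (1.2) and (A5), it suffices that $nq^kr_n^2\to\infty$.*

*(iv) Under (A4), the power of $R_n$ tends to one against any sequence of laws with $nq^{k+1}\tau^2\to\infty$. If $X\sim N(0,I_p)$ and (1.2) holds in the linear case of (A5), it suffices that $nq^{k+1}r_n^2\to\infty$. In that case the power of $R_n'$ tends to one if $nq^kr_n^2/\sqrt p\to\infty$.*

**Remark 1.** The advantage of $KS_n$ can be seen for $S(t)=t^2-1$. The nonlinear part of $E(Y\mid Z)$ is $r_n\varrho^2(Z^2-1)$, whereas
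$$
\operatorname{var}(Y\mid Z)=\text{const}+(1-\varrho^2)(\vartheta_2+2r_n\varrho Z)^2.
$$
The departure thus changes the residual distribution at order $r_n\varrho$, and the mean only at order $r_n\varrho^2$.

To first order, minimizing over $\alpha$ discards a multiple of the residual density, as a martingale transformation does. In Tan, Guo and Zhu (2022) the entire first-order drift is such a multiple, which causes their rate $n^{-1/4}$. Here the residual contains the unresolved part of the index, and the drift has a different shape (Lemma S2).

## 5 Detection boundaries

Call a test *valid* for a family of null laws if its maximal rejection probability over the family is at most $\zeta+o(1)$. Let $\mathcal A(m)$ be the family of laws (1.1) with link $m$ and $X\sim N(0,I_p)$ that satisfy (A2) and have $\varepsilon$ independent of $X$. Thus $\beta$ and the error law are unknown.

Say that a test *detects* $m=m_n$ if its minimal power over $\mathcal A(m)$ tends to one. Say that $m$ is *undetectable* if the minimal power of every valid test is at most $\zeta+o(1)$. Throughout this section $B$ is a sufficiently large constant.

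Let $\mathcal N(\mathcal M)$ consist of the laws (1.1) with $X\sim N(0,I_p)$, a link in $\mathcal M$, and (A2). Write $D_n=D_{n,\infty}$.

**Theorem 5.1.** *Let $n^{1+\eta}\le p\le n^2$ for a fixed $\eta>0$, and take $L\ge1/\eta$. Let the nonempty class $\mathcal M\subset\mathcal L$ and the link $m\in\mathcal L$ be arbitrary; both may depend on $n$. For the null family $\mathcal N(\mathcal M)$:*

*(i) if $D_n(m,\mathcal M)\to\infty$, the valid test $MD_n$ detects $m$;*

*(ii) if $D_n(m,\mathcal M)\to0$, then $m$ is undetectable.*

With $T$ and $G$ independent standard normal variables, (4.1) can be written as
$$
D_n^2(m,\mathcal M)=n\inf_{m_0\in\mathcal M}E\Big[E\big\{(m-m_0)(T)\,\big|\,\sqrt q\,T+\sqrt{1-q}\,G\big\}^2\Big].
$$
This is the sense in which dimension acts as measurement error.

Under (1.2) and (A5), call $r_n^*$ the *detection boundary* if two statements hold. First, one valid test detects $m_0+r_nS$ whenever $r_n/r_n^*\to\infty$. Second, $m_0+r_nS$ is undetectable whenever $r_n/r_n^*\to0$.

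Among the laws with affine $E(Y\mid X)$ that satisfy (A2), define three families:

- $\mathcal N_1$: (A1) holds and $\varepsilon$ is independent of $X$;
- $\mathcal N_2$: (A1) holds;
- $\mathcal N_3$: (A4) holds, $EX=0$ and $\operatorname{cov}(X)=I_p$.

**Theorem 5.2.** *Assume (A5). For every sequence $p=p_n$, the detection boundary is*
$$
r_n^*=n^{-1/2}(1+p/n)^{\nu/2},
$$
*where $\nu=k$ for the null family $\mathcal N(\mathcal M_\Lambda)$. In the linear case, $\nu=1$ for $\mathcal N_1$, $\nu=k$ for $\mathcal N_2$, and $\nu=k+1$ for $\mathcal N_3$.*

The alternatives always have Gaussian predictors and independent errors. The larger exponents are therefore the price of keeping the level over a larger null family.

The lower bounds come from the following inequality, which is not specific to regression. Let $u$ have any prior distribution. Given $u$, let $O_1,O_2,\dots$ be independent with the positive density
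$$
\ell_\theta(\cdot\mid u)=(1-\theta)\ell_0(\cdot\mid u)+\theta\ell_1(\cdot\mid u).
$$
Assume that the scores $s_i=\partial_\theta\log\ell_\theta(O_i\mid u)$ are square integrable. Put
$$
I_n=E\Big\{E\Big(\sum_{i\le n}s_i\,\Big|\,O_1,\dots,O_n\Big)^2\Big\},\qquad a_n=E\big\{E(s_1\mid O_1,\dots,O_n)^2\big\}.
$$
Then $I_n$ is the Fisher information for $\theta$ after $u$ has been integrated out.

**Proposition 2.** $I_n\le6n\,a_{2n}$.

It is thus enough to bound the information in one observation when the others are used to learn $u$. Leave-one-out arguments are familiar from the cavity method (see Barbier et al., 2019). The choice of sample size in our proof resembles the pinning argument of Montanari (2008). For index models, Proposition 2 yields the following comparison.

**Proposition 3.** *Let $F$ be a probability measure on $\mathbb R$. Let $\ell_0,\ell_1$ be probability densities with respect to $N(0,1)\otimes F$ such that, for some constant $A_0$,*
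$$
A_0^{-1}e^{-A_0|t|}\le\ell_i(t,y)\le A_0e^{A_0|t|},\qquad |\ell_1-\ell_0|(t,y)\le\delta e^{A_0|t|}.
$$
*Put $\Delta_j(y)=E\{h_j(G)(\ell_1-\ell_0)(G,y)\}$. Draw $u$ uniformly from the unit sphere of $\mathbb R^p$. Then draw $n$ independent observations with density $\ell_i(u^\top x,y)$ with respect to $N(0,I_p)\otimes F$, and call their marginal law $Q_i$. If $p\le n^2$, then for every integer $l\ge0$,*
$$
\mathrm{TV}(Q_0,Q_1)^2\le C(A_0,l)\,n\Big\{\sum_{j\le l}q^j\int\Delta_j^2\,dF+q^{l+1}\delta^2\Big\}.
$$

Matching Hermite coefficients along a hidden direction is a standard device for computational lower bounds against pure noise (Diakonikolas, Kane and Stewart, 2017; Damian et al., 2024). The latter paper also shows that transforming the response can lower the Hermite rank, an effect related to Remark 1. Proposition 3 constrains all tests, and it applies when both mixtures are easily distinguished from noise.

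**Remark 2.** For logistic regression, the lower bound also holds with binary responses, provided that $|S|\le Cm_0(1-m_0)$. Apply Proposition 3 with $F$ uniform on $\{0,1\}$, $l=k-1$ and $\ell_i(t,y)=2m_i(t)^y\{1-m_i(t)\}^{1-y}$, where $m_1=m_0+r_nS$.

## 6 Discussion

The link of a regression model can be tested at the parametric rate for every fixed ratio $p/n$. It can still be tested when $p$ is polynomially larger than $n$. Neither sparsity nor a consistent estimator of $\beta$ is needed.

The results have several limitations.

- The boundaries concern departures along the index of the model. We do not treat departures in other unknown directions, or general conditional moment restrictions.
- For nonlinear null classes, we assume Gaussian predictors with known mean and covariance.
- The exponent $\nu=1$ is attained here only for the linear null model.
- We have not shown that the rate of $R_n'$ is optimal.
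- The tests other than $W_n$ are conservative, and we report no numerical study.

## Supplementary material

We use two standard Gaussian facts. If $G,G'$ are jointly standard normal with correlation $\rho$, then
$$
E\{h_j(G)h_l(G')\}=\rho^jI(j=l). \tag{S.1}
$$
If $P$ is a polynomial of degree $j$ in Gaussian variables and $s\ge2$, hypercontractivity gives
$$
\|P\|_s\le(s-1)^{j/2}\|P\|_2. \tag{S.2}
$$
See O'Donnell (2014, Chapters 9 and 11).

### S1 Proofs for Section 2

**Proof of Proposition 1.** The first assertion follows from (S.1) and $E(\varepsilon\mid X)=0$.

Put $u=\Sigma^{1/2}\beta$, $V=\Sigma^{-1/2}(X-EX)$ and $\hat w=\Sigma^{-1/2}\hat b=\overline{YV}-\bar Y\bar V$. Then $|u|=1$ and $E(YV)=c_1(m)u$. By (A2), for every deterministic $v$,
$$
E\big[v^\top\{\hat w-c_1(m)u\}\big]^2\le C|v|^2/n.
$$
Summing over a basis gives $E|\hat w|^2\le C/q$. Taking $v=\Sigma u$ gives
$$
\varrho=\frac{u^\top\Sigma\hat w}{|\Sigma\hat w|}=\frac{c_1(m)\,u^\top\Sigma u+O_p(n^{-1/2})}{|\Sigma\hat w|}. \tag{S.3}
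$$
The leading term of the numerator is at least $1/(AB)$, and the denominator is $O_p(q^{-1/2})$. ∎

**Proof of Theorem 2.1.** We condition on the first part of the sample. All bounds are uniform in $\hat b$.

(i) Since $X$ is Gaussian and $\varepsilon$ is independent of $X$, there is an $\alpha_0$ for which $Y-\alpha_0Z$ is independent of $Z$. Order the observations by $Y_i-\alpha_0Z_i$, breaking ties by their indices. The reordered $Z_i$ are still independent and standard normal. Every value of $\hat U_n(t,\alpha_0)$ is one of their centered, normalized partial sums. Hence $KS_n\le\sup_t|\hat U_n(t,\alpha_0)|$ is bounded by a copy of $K^*$.

(ii) Let $h=(h_0(Z),\dots,h_L(Z))^\top$. A nonzero polynomial in $Z$ vanishes with probability zero. By compactness, $\sup_{|v|=1}P(|v^\top h|\le x)\to0$ as $x\downarrow0$. For unit $v$ and a small fixed $x$, it follows that
$$
E\{\varepsilon^2(v^\top h)^2\}\ge x^2\big\{E\varepsilon^2-\|\varepsilon\|_4^2\,P(|v^\top h|\le x)^{1/2}\big\}\ge1/C. \tag{S.4}
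$$
We may compute $W_n$ in the basis $h$. The population coefficient vector is $\mu=E(Yh)$. Put $e=Y-\mu^\top h$. The vector $eh$ has mean zero and bounded fourth moments. Its covariance dominates $E(\varepsilon^2hh^\top)$, so its eigenvalues lie in $[1/C,C]$.

The sample Gram matrix of $h$ converges to the identity. Lyapunov's theorem and the law of large numbers then give the normal approximation for the least squares coefficients, and consistency of their estimated covariance. These facts use only (A1) and (A2).

Under the null hypothesis $E(Y\mid Z)$ is affine. Thus $\mu_2=\dots=\mu_L=0$, which proves the claim.

(iii) The covariance of $Yh$ also dominates $E(\varepsilon^2hh^\top)$. By the same argument, the quadratic form in $MD_n$, evaluated at the true pair $(m,\varrho)$, converges to $\chi^2_{L+1}$.

It remains to bound the unconditional probability that this pair is infeasible. We have
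$$
|\hat b|\varrho=\beta^\top\hat b=n_1^{-1}\sum_{i\le n_1}(Y_i-EY)T_i+O_p(n^{-1}).
$$
The summands have mean $c_1(m)$ and variance at most $\sqrt{3\kappa}$, where $\kappa=E(Y-EY)^4$. Also $\hat\kappa/\kappa\to1$ in probability. By Chebyshev's inequality, the probability of infeasibility is at most $\sqrt3\,\zeta/4+o(1)$. Since $\sqrt3/4<1/2$, the result follows. ∎

### S2 Proof of Theorem 3.1

**Lemma S1.** *Assume (A2) and (A4). Let $\Psi(X,Y;w_1,\dots,w_l)$ be affine in each $w_i\in\mathbb R^{p+1}$, with $L^2$ norm at most $\prod_i(1+|w_i|)$. Let $\hat w_1,\dots,\hat w_l$ be averages of $Y\tilde X$ over different blocks. Let $\hat\Psi$ be the average of $\Psi(X,Y;\hat w_1,\dots,\hat w_l)$ over a further block. Then, with $w=E(Y\tilde X)$,*
$$
E\hat\Psi=E\Psi(X,Y;w,\dots,w),\qquad\operatorname{var}(\hat\Psi)\le C/(nq^l).
$$

*Proof.* The mean is computed by independence. The moment conditions give $|w|\le C$ and $\operatorname{var}(v^\top\hat w_i)\le C|v|^2/n$. Hence $E(1+|\hat w_i|)^2\le C/q$. The expected conditional variance of $\hat\Psi$, given the $\hat w_i$, is therefore at most $C/(nq^l)$.

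The conditional mean is affine in $\hat w_i$, with a slope of norm at most $\prod_{j\ne i}(1+|\hat w_j|)$. By the Efron–Stein inequality, its variance is at most $C/(nq^{l-1})$. ∎

Hölder's inequality and Lemma S1 with $l=k+1$ give
$$
\operatorname{var}(\hat\tau)\le C/(nq^{k+1}). \tag{S.5}
$$
In case (i), $E(Y\mid X)=EY+b^\top X$. Thus $\tau=0$, and Chebyshev's inequality applies.

For (ii), put $v_n=1/(nq^k)$, $\tau_0=E\hat\tau_0$ and $\gamma=E\hat\gamma$. By (A4), $\|g(X;b_1,\dots,b_k)\|_4\le C\prod_l|b_l|$. Lemma S1 gives $\operatorname{var}(\hat\tau_0)\le Cv_n$ and $\operatorname{cov}(\hat\gamma)\preceq Cv_nI$. Consequently,
$$
\operatorname{var}(\hat\gamma^\top\hat\gamma')\le C(v_n|\gamma|^2+pv_n^2). \tag{S.6}
$$
By Chebyshev's inequality, with probability at least $1-\zeta$ we have both
$$
\hat\tau_0^2\le2\tau_0^2+Cv_n,\qquad|\gamma|^2\le2\hat\gamma^\top\hat\gamma'+C\sqrt p\,v_n.
$$
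Under the null hypothesis $\tau_0=\theta^\top\gamma$, so $\tau_0^2\le B^2|\gamma|^2$. On this event $R_n'\le C$. ∎

### S3 Proof of Theorem 4.1

**Lemma S2.** *Let $(Z,T)$ be jointly standard normal with correlation $\varrho$. Let $Y=\vartheta_1+\vartheta_2T+rS(T)+\varepsilon$, with $\vartheta$ and $S$ as in (A5). Suppose that $\varepsilon$ is independent of $(Z,T)$ and $E\varepsilon^2\le B$. There is an $\eta_0>0$, depending only on $\vartheta$, $S$ and $B$, such that for $0<r,\varrho\le\eta_0$,*
$$
\inf_\alpha\sup_t\big|E\{Z\,I(Y-\alpha Z\le t)\}\big|\ge\eta_0\,r\varrho.
$$

*Proof.* Suppose not. Then there are $r_i\to0$, $\varrho_i\to0$, error laws and slopes $\alpha_i$ for which the supremum is $o(r_i\varrho_i)$. Put $e_i=Y-\alpha_iZ$. Integrating over $t$ and using $EZ=0$, we obtain
$$
|E\{Z\varphi(e_i)\}|\le\|\varphi'\|_{L^1(\mathbb R)}\;o(r_i\varrho_i), \tag{S.7}
$$
uniformly over smooth $\varphi$ with integrable derivative.

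The error laws are tight. Along a subsequence, $(Z,T,\varepsilon)$ therefore converges in law to a triple $(Z,T,\varepsilon_*)$ of independent variables. Put $Y_*=\vartheta_1+\vartheta_2T+\varepsilon_*$.

We first show that $\alpha_i\to0$. Otherwise $1/\alpha_i\to x\in\mathbb R$ along a further subsequence. Take $\varphi(e)=\arctan(e/\alpha_i)$ in (S.7). In the limit, $E\{Z\arctan(xY_*-Z)\}=0$. But Gaussian integration by parts shows that this expectation is negative.

Now take $\varphi'=\psi$, a smooth function with compact support. Integration by parts in $Z$ gives
$$
E\{Z\varphi(e_i)\}=r_i\varrho_i\,E[\{S'(T)-\lambda_i\}\psi(e_i)],\qquad\lambda_i=\frac{\alpha_i-\varrho_i\vartheta_2}{r_i\varrho_i}.
$$
By (S.7), the last expectation tends to zero. Choosing one $\psi$ with $E\psi(Y_*)>0$ shows that $\lambda_i$ has a finite limit $\lambda$. Hence $E[\{S'(T)-\lambda\}\psi(Y_*)]=0$ for every such $\psi$. Taking Fourier transforms,
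$$
E\big[\{S'(T)-\lambda\}e^{\mathrm is\vartheta_2T}\big]\;Ee^{\mathrm is\varepsilon_*}=0\qquad(s\in\mathbb R).
$$
The second factor is nonzero near $s=0$, and the first is entire in $s$. So the first factor vanishes identically, and $S'\equiv\lambda$. This contradicts $k\ge2$. ∎

We now prove the four parts of the theorem.

(i) By the proof of Theorem 2.1(ii), the conditional power differs by $o(1)$ from that of a noncentral $\chi^2_{L-1}$ variable. Its noncentrality is at least $C^{-1}n\sum_{j=2}^Lc_j(m)^2\varrho^{2j}$. Both assertions follow from $\sqrt q/\varrho=O_p(1)$.

(ii) Use the notation of (S.3). Given the pairs $(T_i,Y_i)$, the vector $(I-uu^\top)\hat w$ is centered Gaussian with covariance $s_Y^2(I-uu^\top)/n_1$, where $s_Y^2$ is the sample variance. Since $p/n\to\infty$, we have $|\hat w|\to\infty$ and hence $\varrho\to0$ in probability.

The functions $zI(y-\alpha z\le t)$ form a fixed VC-subgraph class with envelope $|z|$. The expected supremum of its empirical process is bounded by a constant times $\|Z\|_2$ (van der Vaart and Wellner, 1996, Theorems 2.6.7 and 2.14.1). Also $\bar Z=O_p(n^{-1/2})$. Lemma S2 therefore gives
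$$
KS_n\ge\{1+o_p(1)\}\,\eta_0\sqrt{n_2}\,r_n\varrho-O_p(1),
$$
which diverges by Proposition 1.

(iii) Write $c_j=c_j(m)$. For a large constant $K$, the following bounds hold together with limiting probability as close to one as desired:
$$
|\hat\mu-\mu(m,\varrho)|+\epsilon_n+\big||\hat b|\varrho-c_1\big|\le Kn^{-1/2},\qquad\|\hat\Omega\|\le K,\qquad\frac1{2A}\le|\hat b|\le Kq^{-1/2}.
$$
Suppose that the test accepts on this event; constants may now depend on $K$. Then some feasible pair $(m_0,\rho)$, with coefficients $c_j^0=c_j(m_0)$, satisfies
$$
|c_j\varrho^j-c_j^0\rho^j|\le Cn^{-1/2}\qquad(0\le j\le L).
$$
Replace $\varrho$ by $c_1/|\hat b|$ and $\rho$ by $c_1^0/|\hat b|$. All four numbers are bounded, and each replacement costs $O(n^{-1/2})$. Multiplying by $|\hat b|^j$ gives
$$
|c_jc_1^j-c_j^0(c_1^0)^j|\le C(nq^j)^{-1/2}.
$$
Since $c_1,c_1^0\ge1/A$, the case $j=1$ gives $|c_1-c_1^0|\le C(nq)^{-1/2}$. It follows that $|c_j-c_j^0|\le C(nq^j)^{-1/2}$ for all $j\le L$. Thus $D_{n,L}\le C$, which is false for large $n$.

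Under (A5), the map $\vartheta\mapsto(c_0,c_1)$ on $\mathcal M_\Lambda$ has Jacobian
$$
E\{\Lambda'(\vartheta_1+\vartheta_2G)(1,G)^\top(1,G)\}.$$
This matrix is uniformly positive definite on the convex set $\Theta$. So $\vartheta$, and with it $c_k$, is a Lipschitz function of $(c_0,c_1)$. Since $c_0(S)=c_1(S)=0$, every $m'\in\mathcal M_\Lambda$ satisfies
$$
r_n|c_k(S)|\le|c_k(m-m')|+C\{|c_0(m-m')|+|c_1(m-m')|\}.
$$
Hence $D_{n,L}^2\ge nq^kr_n^2/C$.

(iv) The first assertion follows from (S.5). For the Gaussian alternatives, $b=\vartheta_2\beta$, and therefore
$$
\tau=\tau_0=r_n\vartheta_2^k\sqrt{k!}\,c_k(S),\qquad\gamma=0.
$$
The remaining assertions follow from $\operatorname{var}(\hat\tau_0)\le Cv_n$ and (S.6). ∎

### S4 Proofs of Propositions 2 and 3

**Proof of Proposition 2.** Each $s_i$ has mean zero given $u$ and the other observations. By conditional Jensen's inequality, both $I_n$ and $a_n$ are therefore nondecreasing in $n$.

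Fix $N\ge2$ and put $\psi_i=E(s_i\mid O_1,\dots,O_N)$. Define
$$
\psi_1'=E(s_1\mid O_1,O_3,\dots,O_N),\qquad\psi_2'=E(s_2\mid O_2,O_3,\dots,O_N).
$$
Since $\psi_1'$ is a function of observations other than $O_2$, we have $E(\psi_1'\psi_2)=E(\psi_1's_2)=0$. Likewise $E(\psi_1\psi_2')=0$.

Given $(u,O_3,\dots,O_N)$, the variables $\psi_1'$ and $\psi_2'$ are independent and identically distributed. Thus $E(\psi_1'\psi_2')\ge0$. It follows that
$$
E(\psi_1\psi_2)\le E\{(\psi_1-\psi_1')(\psi_2-\psi_2')\}\le E(\psi_1-\psi_1')^2=a_N-a_{N-1}.
$$
By exchangeability, $I_N\le Na_N+N^2(a_N-a_{N-1})$.

The $n$ increments $a_N-a_{N-1}$ with $n<N\le2n$ sum to at most $a_{2n}$. One of them is therefore at most $a_{2n}/n$. For that $N$,
$$
I_n\le I_N\le2na_{2n}+4na_{2n}.\qquad∎
$$

The next lemma is a version of the hypercontractive level inequalities; compare O'Donnell (2014, Section 9.5) and Klartag and Regev (2011). Let $\sigma$ be the uniform distribution on the unit sphere.

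**Lemma S3.** *Let $\Pi$ have density $\pi$ with respect to $\sigma$, and put $M=\log\int\pi^2d\sigma\ge0$. Let $u,u'$ be independent with law $\Pi$. For every integer $j\ge1$,*
$$
E|u^\top u'|^j\le C_j\,\omega^j,\qquad\omega=\min\{1,(M+\sqrt p)/p\}.
$$

*Proof.* By the Cauchy–Schwarz inequality we may take $j$ even. Let $\Gamma=E_\Pi u^{\otimes j}$, with Hilbert–Schmidt norm $\|\Gamma\|$, and let $P(x)=\langle\Gamma,x^{\otimes j}\rangle$. Then
$$
\|\Gamma\|^2=E(u^\top u')^j=E_\Pi P(u).
$$
Take $s=M+2$. Interpolation between $L^1$ and $L^2$ gives $\|\pi\|_{s/(s-1)}\le e^{M/s}\le e$. By Hölder's inequality, $\|\Gamma\|^2\le e\|P\|_{L^s(\sigma)}$.

Let $\xi\sim N(0,I_p)$. In the Hermite expansion of $P(\xi)$, the component of degree $j-2l$ has as coefficient tensor the $l$-fold trace of $\Gamma$, multiplied by $j!/\{2^ll!(j-2l)!\}$. That trace has norm at most $p^{l/2}\|\Gamma\|$. By (S.2),
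$$
\|P(\xi)\|_s\le C_j\|\Gamma\|\sum_{l\le j/2}p^{l/2}s^{j/2-l}\le C_j\|\Gamma\|(s+\sqrt p)^{j/2}.
$$
The length and the direction of $\xi$ are independent, so $\|P(\xi)\|_s\ge p^{j/2}\|P\|_{L^s(\sigma)}$. Combining these bounds gives $\|\Gamma\|\le C_j\{(s+\sqrt p)/p\}^{j/2}$. Finally, $\|\Gamma\|\le1$. ∎

**Proof of Proposition 3.** Put $\Delta=\ell_1-\ell_0$ and $\ell_\theta=\ell_0+\theta\Delta$. The mixture density is a polynomial in $\theta$, and its derivative has $L^1$ norm at most $I_n(\theta)^{1/2}$. By Proposition 2,
$$
\mathrm{TV}(Q_0,Q_1)^2\le\tfrac14\sup_{0\le\theta\le1}I_n(\theta)\le\tfrac32\,n\sup_{0\le\theta\le1}a_{2n}(\theta). \tag{S.8}
$$
Fix $\theta$. Let $\Pi$ be the posterior law of $u$ given $O_2,\dots,O_{2n}$, and define $M$ and $\omega$ as in Lemma S3.

*Step 1: the posterior is diffuse.* Put $\mathcal K(v)=\prod_{i=2}^{2n}\ell_\theta(v^\top X_i,Y_i)$. Jensen's inequality gives
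$$
e^M=\frac{\int\mathcal K^2\,d\sigma}{(\int\mathcal K\,d\sigma)^2}\le\iint\mathcal K(v)^2\,\mathcal K(v')^{-2}\,d\sigma(v)\,d\sigma(v').
$$
Given the true direction $u$, the expectation of the integrand factorizes over the observations. Each factor is at most
$$
A_0^5\,E\exp\{A_0(|u^\top\xi|+2|v^\top\xi|+2|v'^\top\xi|)\}\le C.
$$
Hence $Ee^M\le e^{Cn}$, which implies $EM^j\le C_jn^j$. Since $\sqrt p\le n$, we obtain
$$
E\omega^j\le C_jq^j. \tag{S.9}
$$

*Step 2: the information in one observation.* Given the other observations, $O_1$ has density $E_\Pi\ell_\theta(u^\top x,y)$. Put $H_y(x)=E_\Pi\Delta(u^\top x,y)$. At $O_1=(x,y)$, the conditional mean of $s_1$ is $H_y(x)/E_\Pi\ell_\theta(u^\top x,y)$. Therefore
$$
a_{2n}=E\int E_\xi\Big\{\frac{H_y(\xi)^2}{E_\Pi\ell_\theta(u^\top\xi,y)}\Big\}\,dF(y).
$$
By Jensen's inequality, the reciprocal of the denominator is at most $A_0E_\Pi e^{A_0|u^\top\xi|}$. The $L^2$ norm of this function of $\xi$ is bounded. The Cauchy–Schwarz inequality gives
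$$
a_{2n}\le C\,E\int\|H_y(\xi)\|_4^2\,dF(y), \tag{S.10}
$$
where the norms are taken over $\xi$, with $\Pi$ fixed.

*Step 3: Hermite expansion.* Put $K=3(l+1)$ and write
$$
H_y(\xi)=\sum_{j<K}\Delta_j(y)\,E_\Pi h_j(u^\top\xi)+H_y^+(\xi).
$$
The envelope of $\Delta$ gives $\sum_j\Delta_j(y)^2\le C\delta^2$. By (S.1), (S.2) and Lemma S3,
$$
\|E_\Pi h_j(u^\top\xi)\|_4^2\le3^jE_{\Pi\otimes\Pi}(u^\top u')^j\le C\omega^j\qquad(j<K),
$$
and
$$
\|H_y^+\|_2^2=\sum_{j\ge K}\Delta_j(y)^2\,E_{\Pi\otimes\Pi}(u^\top u')^j\le C\delta^2\omega^K.
$$
Minkowski's inequality, applied to $H_y$ and to the finite sum, gives $\|H_y^+\|_8\le C\delta$. By interpolation,
$$
\|H_y^+\|_4^2\le\|H_y^+\|_2^{2/3}\,\|H_y^+\|_8^{4/3}\le C\delta^2\omega^{l+1}.
$$
Thus $\|H_y\|_4^2\le C\{\sum_{j\le l}\Delta_j(y)^2\omega^j+\delta^2\omega^{l+1}\}$. The proposition follows from (S.8)–(S.10). ∎

### S5 Proofs of Theorems 5.1 and 5.2

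**Upper bounds.** In Theorem 5.1 we have $nq^{L+1}\le n^{-\eta}$. Hence $D_n^2-D_{n,L}^2\to0$, and part (i) follows from Theorems 2.1(iii) and 4.1(iii).

In Theorem 5.2, use $MD_n$ for $\mathcal N(\mathcal M_\Lambda)$, $W_n$ for $\mathcal N_2$, and $R_n$ for $\mathcal N_3$. For $\mathcal N_1$, reject if either $W_n$ or $KS_n$ rejects at level $\zeta/2$. Theorem 4.1(i) covers subsequences with $p=O(n)$, and Theorem 4.1(ii) covers subsequences with $p/n\to\infty$.

**Lower bounds.** It suffices to construct a mixture of null laws and a mixture of alternative laws whose total variation distance tends to zero.

In Theorem 5.2 we may assume $p\le n^2$. For larger $p$, support $\beta$ on the first $n^2$ coordinates. In that dimension $nq^\nu\le1$, so the bounds below apply to every $r_n\to0$.

For $\lambda\ge1$, let $F$ have density $f(y)\propto(\lambda^2+y^2)^{-5}$. It has mean zero and a finite eighth moment. Put $J=-f'/f$. Then $|J|\le5/\lambda$, $\int J\,dF=0$ and $\int yJ\,dF=1$. The inequality $(\lambda^2+y^2)^{1/2}\le\{\lambda^2+(y-x)^2\}^{1/2}(1+|x|)$ and the mean value theorem give
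$$
(1+|x|)^{-10}\le\frac{f(y-x)}{f(y)}\le(1+|x|)^{10}, \tag{S.11}
$$
$$
\frac{|f(y-x)-f(y-x')|}{f(y)}\le\frac5\lambda|x-x'|(1+|x|+|x'|)^{10}. \tag{S.12}
$$
These bounds verify the envelope conditions of Proposition 3 in each construction below.

Polynomials are linearly independent on $[-1,1]$. We can therefore choose bounded functions $d_0,\dots,d_{L+1}$, supported on that interval, with
$$
E\{d_j(G)h_l(G)\}=I(j=l)\qquad(0\le j,l\le L+1).
$$

*(a) Gaussian predictors, conditional mean restriction only.* Let $m_0,m_1\in\mathcal L$ satisfy $|m_1-m_0|\le\delta e^{A|t|}$, where $\delta\le C$. Put
$$
\ell_1(t,y)=\frac{f\{y-m_1(t)\}}{f(y)},\qquad\tilde\ell_0(t,y)=\frac{f\{y-m_0(t)\}}{f(y)},
$$
$$
K_j(y)=E\{h_j(G)(\ell_1-\tilde\ell_0)(G,y)\}.
$$
Then $|K_j|\le C\delta/\lambda$, $\int K_j\,dF=0$ and $\int yK_j\,dF=c_j(m_1-m_0)$. Define
$$
\ell_0(t,y)=\tilde\ell_0(t,y)+\sum_{j\le L}d_j(t)\{K_j(y)-c_j(m_1-m_0)J(y)\}.
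$$
By (S.11), $\tilde\ell_0$ is bounded below for $|t|\le1$, uniformly in $\lambda$. Fix $\lambda$ so large that the added term is at most $\tilde\ell_0/2$ in absolute value.

For every $t$, the added term has zero mass and zero first moment in $y$. Thus $\ell_0$ describes a model with standard Gaussian predictors and link $m_0$. It satisfies (A2) when $B$ is large. The law given by $\ell_1$ belongs to $\mathcal A(m_1)$.

By construction, $\Delta_j=c_j(m_1-m_0)J$ for $j\le L$. For $l\le L$, Proposition 3 gives
$$
\mathrm{TV}^2\le Cn\Big\{\sum_{j\le l}q^jc_j(m_1-m_0)^2+q^{l+1}\delta^2\Big\}.
$$
For Theorem 5.1(ii), take $m_1=m$, $l=L$ and $\delta=2A$, and let $m_0$ attain the infimum in $D_n^2$ up to $o(1)$. The right side tends to zero.

For $\mathcal N(\mathcal M_\Lambda)$ and $\mathcal N_2$, take $m_1=m_0+r_nS$, $l=k-1$ and $\delta=Cr_n$. Then $\mathrm{TV}^2\le Cnq^kr_n^2$.

In the two remaining cases, $m_0(t)=\vartheta_1+\vartheta_2t$, $m_1=m_0+r_nS$ and $\lambda=1$.

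*(b) Standardized non-Gaussian predictors.* Keep $\ell_1$ as in (a), but now set
$$
\tilde\ell_0(t,y)=\{1+r_n\alpha\,d_{k+1}(t)\}\frac{f\{y-m_0(t)\}}{f(y)},\qquad\alpha=\frac{c_k(S)}{\vartheta_2\sqrt{k+1}}.
$$
For large $n$ this is a positive density. Since $d_{k+1}$ is orthogonal to $h_0,h_1,h_2$, the index still has mean zero and variance one.

Define $K_j$ as before. For $j\le k$ we have $|K_j|\le Cr_n$ and $\int K_j\,dF=0$. The recursion $th_j=\sqrt{j+1}\,h_{j+1}+\sqrt j\,h_{j-1}$ gives
$$
\int yK_j\,dF=r_nc_j(S)-r_n\alpha\vartheta_2\sqrt{k+1}\,I(j=k)=0\qquad(j\le k).
$$
Put $\ell_0=\tilde\ell_0+\sum_{j\le k}d_j(t)K_j(y)$. For large $n$, the added term is at most $\tilde\ell_0/2$ in absolute value. It changes neither the law of the index nor the regression function.

The component of $X$ orthogonal to $u$ remains Gaussian and independent of $(T,Y)$. The resulting laws therefore belong to $\mathcal N_3$. Since $\Delta_j=0$ for $j\le k$, Proposition 3 gives $\mathrm{TV}^2\le Cnq^{k+1}r_n^2$.

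*(c) Independent errors.* Let $T$ and $G$ be standard normal and let $e\sim F$, all independent. Consider the two responses
$$
Y^{(0)}=m_0(T)+\{m_1(G)-\vartheta_1+e\},\qquad Y^{(1)}=m_1(T)+\{m_0(G)-\vartheta_1+e\}.
$$
The errors in braces have mean zero and are independent of $T$. The first model belongs to $\mathcal N_1$, and the second to $\mathcal A(m_1)$.

Let $\ell_i$ be the density of $(T,Y^{(i)})$. Averaging (S.11) and (S.12) over $G$ verifies the conditions of Proposition 3 with $\delta=Cr_n$. Interchanging $T$ and $G$ shows that $Y^{(0)}$ and $Y^{(1)}$ have the same distribution, so $\Delta_0=0$. Proposition 3 with $l=0$ gives $\mathrm{TV}^2\le Cnqr_n^2$.

In every case of Theorem 5.2 we have shown that $\mathrm{TV}^2\le Cnq^\nu r_n^2=C(r_n/r_n^*)^2$. This completes the proofs. ∎
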